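# Modularity and Shimura parametrizations of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which complex elliptic curves receive a non-constant map from a Shimura variety. We show that every elliptic curve over a totally real field is modular, so that for these curves a parametrization, when it exists, comes from a quaternion algebra over the smallest possible field. Over each totally real field of even degree we construct infinitely many curves that no Shimura variety parametrizes.

## 1 Introduction

Over $\mathbb Q$, the Shimura–Taniyama conjecture, proved in [W], [TW], [BCDT], has two equivalent forms. The automorphic form says that the representations $\rho_{E,l}$ of an elliptic curve $E$ come from a newform. The geometric form says that $E$ is covered by a modular curve. Over other fields the two forms are different problems.

For the automorphic form, Le Hung [LH] proved that the totally real extensions of degree at most 2 of a fixed totally real field carry only finitely many non-modular $j$-invariants. Modularity was later proved for all totally real fields of degree 2 [FLS] and 3 [DNS], for those of degree 4 not containing $\sqrt5$ [Bo], and for all but finitely many of degree 5 [IIY]. See [DT] for recent work on reducible residual representations. Building on [CN], the preprint [OA] treats all imaginary quadratic fields.

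For the geometric form, the non-CM curves covered by modular curves are exactly the $\mathbb Q$-curves [Ri], [KW]. Parametrizations by Shimura curves are discussed in [GRZ] and [DuT]. The parity obstruction to the usual construction in even degree is well known [Bl]. We settle the geometric form for all complex elliptic curves and all Shimura varieties.

Number fields are subfields of $\overline{\mathbb Q}\subset\mathbb C$. By a *Shimura variety* we mean a quotient $X=\Gamma\backslash D$, where $\Gamma$ is a congruence subgroup of a simply connected semisimple $\mathbb Q$-group $G$ whose symmetric space $D$ is Hermitian. Every component of a Shimura variety in the adelic sense is a finite quotient of such an $X$. We say that $X$ *covers* $E$ if there is a non-constant morphism $X\to E$ over $\mathbb C$. A *Shimura curve attached to $F$* is the case $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SL}_1(B)$, where $F$ is totally real and the quaternion algebra $B/F$ is split at $F\subset\mathbb R$ and at no other real place.

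For $E/\overline{\mathbb Q}$ without CM, let $k=k(E)$ be the fixed field of
$$\{\sigma\in G_{\mathbb Q}: E^\sigma\text{ is isogenous to }E\}.$$
The Tate module gives a projective representation $r_l:G_k\to\mathrm{PGL}_2(\overline{\mathbb Q}_l)$; see section 4. Call a finite place $v$ of $k$ *discrete* if, for some $l$ prime to $v$, the group $r_l(G_{k_v})$ is not contained in a torus. For example, any place below a pole of $j(E)$ is discrete.

**Theorem A** (see Theorem 6.2). *A complex elliptic curve $E$ is covered by a Shimura variety if and only if it has CM or satisfies both of the following:*

1. *$j(E)$ is algebraic and $k(E)$ is totally real;*
2. *$k(E)$ has odd degree or has a discrete place.*

*Such a curve is covered by a Shimura curve.*

**Theorem B** (see Theorems 3.4 and 5.3). *Every elliptic curve $E$ over a totally real field is modular. If $E$ has no CM and is covered by a Shimura variety, then it is covered by a Shimura curve attached to $k(E)$.*

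The field $k(E)$ is optimal: every Shimura curve covering $E$ is attached to a field containing it. Theorem B shows that the finite exceptional set of [LH] is empty. The analogous finiteness statement for the geometric form is false.

**Theorem C** (see Theorem 7.2). *Let $F$ be totally real. If $[F:\mathbb Q]$ is odd, every elliptic curve over $F$ is covered by a Shimura curve. If $[F:\mathbb Q]$ is even, infinitely many $j\in\mathcal O_F$ belong to curves that are covered by no Shimura variety.*

The proofs have three parts.

- **Prime switching (section 3).** We use the cyclic covers, the chain of congruences and the monodromy calculation of [OA], which has antecedents in [Me] and [Da]. These ideas are not ours. To adapt them to totally real fields we pass to the quotient by a dihedral involution. No local conditions are then needed. We give the full argument.
- **Shimura curves (sections 4 and 5).** Constructions of Ribet and Elkies, together with potential modularity, show that (1) and (2) are the exact criterion for Shimura curves.
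- **Higher dimension (section 6).** We show that other Shimura varieties cover no further curves. Related results on the Albanese varieties of particular ball quotients are in [MR], [Cl] and [Li].

Section 7 constructs the exceptional curves.

We do not prove automorphy over general number fields. For the curves of Theorem C, we also do not decide whether a Tate twist of $H^1(E)$ occurs in the higher cohomology of a Shimura variety.

## 2 Modularity lifting

Fix embeddings $\overline{\mathbb Q}\to\overline{\mathbb Q}_l$. Let $F$ be totally real. A continuous representation $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_l)$ is *modular* if $\rho\cong\rho_{\pi,l}$ for a cuspidal representation $\pi$ of $\mathrm{GL}_2(\mathbb A_F)$ of parallel weight 2. We normalize $\rho_{\pi,l}$ so that its determinant is cyclotomic up to finite order. Twisting by a finite order character preserves modularity. A bar denotes semisimplified reduction.

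We use four known results.

**Theorem 2.1** ([BD, Théorème 3.2.2], building on [Ki]). *Let $l\ne5$ be odd. Assume that:*

- *$\rho$ is unramified almost everywhere and has cyclotomic determinant;*
- *$\rho$ is potentially semistable above $l$, with Hodge–Tate weights $0,1$ for each embedding;*
- *$\overline\rho$ is the reduction of a modular representation and is irreducible on $G_{F(\zeta_l)}$.*

*Then $\rho$ is modular.*

**Theorem 2.2** ([LH, §§2–3], [FLS, Theorem 3]). *An elliptic curve $A/F$ is modular if $A[5]$ is absolutely irreducible on $G_{F(\zeta_5)}$.*

**Theorem 2.3** ([BLGGT, Theorem C and Lemma 1.4.3]). *Let $l\geq7$ be unramified in $F$. Suppose that $\rho$ is totally odd, unramified almost everywhere, and crystalline above $l$ with Hodge–Tate weights $0,1$ for each embedding. If $\overline\rho$ is irreducible on $G_{F(\zeta_l)}$, then $\rho$ becomes modular over a finite totally real Galois extension of $F$.*

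**Lemma 2.4** ([BLGGT, Lemma 2.2.2]). *Let $L/F$ be a solvable Galois extension of totally real fields. If $\rho|_{G_L}$ is irreducible and modular, then $\rho$ is modular.*

## 3 Residual modularity and prime switching

Let $E:y^2=h(x)$ be a non-CM elliptic curve over a totally real field $F$. By Serre's open image theorem, choose a prime $p>5$ such that the image of $G_F$ on $E[p]$ contains $\mathrm{SL}_2(\mathbb F_p)$. Put
$$N=3p,\qquad F^+=F(\zeta_N+\zeta_N^{-1}).$$
Since $\mathrm{SL}_2(\mathbb F_p)$ is perfect, $E[p]$ is absolutely irreducible on $G_{F(\zeta_N)}$.

On the quadratic twist $E_t:h(t)y^2=h(x)$, put $R=(t,1)$ and $S=NR$. For all but finitely many $t$, the points $O,\pm R,\pm S$ are distinct. There is then a unique function $f$ on $E_t$ with
$$\operatorname{div}f=(S)-(-S)-N(R)+N(-R),\qquad f(O)=1.$$
The product $f(Z)f(-Z)$ has trivial divisor, so it equals 1.

Let $C_t\to E_t$ be the smooth projective cover $Y^N=f(Z)$. It is totally ramified at $\pm S$ and unramified elsewhere, so it has genus $N$. It has automorphisms
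$$u(Z,Y)=(Z,\zeta_NY),\qquad w(Z,Y)=(-Z,Y^{-1}),$$
with $wuw=u^{-1}$.

**Lemma 3.1.** *The group $H_1(C_t,\mathbb Z)$ is free of rank 2 over $\mathbb Z[\langle u\rangle]$. In a suitable basis, the geometric monodromy of the family contains*
$$\begin{pmatrix}1&\pm c\\0&1\end{pmatrix},\qquad \begin{pmatrix}1&0\\ \pm c&1\end{pmatrix},\qquad c=2-u-u^{-1}.$$

*Proof.* Pull back by $t=x(R)$. The base curve becomes the constant curve $E=\mathbb C/(\mathbb Za+\mathbb Zb)$, with a moving point $R$. In terms of the Weierstrass function $\sigma$,
$$f(z)=\frac{\sigma(z-NR)\,\sigma(z+R)^N}{\sigma(z+NR)\,\sigma(z-R)^N}.$$
Consider the loops $\alpha=b/2+\mathbb Ra$ and $\beta=a/2+\mathbb Rb$ in $E$. For small $R$, the function $f$ is close to 1 on $\alpha\cup\beta$. The cover is therefore trivial there, and its sheets are labelled by the root of unity nearest to $Y$.

The lifts $\alpha_i,\beta_i$, for $i\in\mathbb Z/N$, have the standard symplectic intersection matrix. Hence they form a basis of $H_1(C_t,\mathbb Z)$, and $u$ shifts the indices.

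Move $R$ along $sa/N$ for $0<s<1/2$. The branch points $\pm sa$ never meet $\alpha\cup\beta$. So the cover stays trivial outside the slit $[-sa,sa]$, and crossing the slit changes the sheet by one.

For $s$ close to $1/2$, let $\delta$ be a small circle about $a/2$ enclosing both branch points. It crosses the slit twice. Each lift of $\delta$ misses every $\alpha_j$. It meets two consecutive $\beta_j$ once each, with opposite signs, and misses the others. The lifts therefore have classes $\pm(\alpha_i-\alpha_{i+1})$.

When $R$ circles $a/(2N)$, the branch points make a full twist inside $\delta$. Outside $\delta$, the family of covers is topologically trivial over the whole parameter disc. The monodromy is thus the product of the Dehn twists about the lifts of $\delta$. It fixes each $\alpha_j$ and sends
$$\beta_j\longmapsto\beta_j\pm(2\alpha_j-\alpha_{j-1}-\alpha_{j+1}).$$
This is the first matrix. The path $sb/N$ gives the second. The basis is the same, since both paths start in the region of small $R$. ∎

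Now let $t\in F$ and $J=\mathrm{Jac}(C_t)$. For a character $\theta$ of $\langle u\rangle$, let $V_\theta$ be the $\theta$-part of $V_lJ\otimes\overline{\mathbb Q}_l$. It is a two-dimensional representation of $G_{F(\zeta_N)}$.

**Lemma 3.2.** *As $l$ varies, the $V_\theta$ extend to a compatible system $W_\theta$ of representations of $G_{F^+}$ satisfying the first two conditions of Theorem 2.1. If $\theta$ has order 3, then $W_\theta$ comes from an elliptic curve over $F^+$.*

*Proof.* For $\theta=1$ take the Tate module of $E_t$.

For $\theta\ne1$, put $A=(1+w)J$. The endomorphism $u+u^{-1}$ preserves $A$ and is defined over $F^+$. Let $W_\theta$ be its eigenspace for $\theta(u)+\theta(u)^{-1}$. The involution $w$ interchanges $V_\theta$ and $V_{\theta^{-1}}$, so projection gives an isomorphism
$$W_\theta=(V_\theta\oplus V_{\theta^{-1}})^w\cong V_\theta$$
of $G_{F(\zeta_N)}$-modules.

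Also $w=-1$ on $V_1$. Thus $A$ is isogenous over $F^+$ to $A_3\times A_p\times A_{3p}$, where $A_m$ has dimension $\varphi(m)/2$ and real multiplication by $\mathbb Q(\zeta_m+\zeta_m^{-1})$. The $W_\theta$ are the usual compatible systems of these abelian varieties. The Weil pairing makes their determinants cyclotomic. Their Hodge–Tate weights lie in $\{0,1\}$ and sum to 1. Finally, $A_3$ is an elliptic curve. ∎

**Lemma 3.3.** *If $\theta/\theta'$ has order $l\in\{3,p\}$, then the mod $l$ representations $\overline V_\theta$ and $\overline V_{\theta'}$ are isomorphic.*

*Proof.* Let $v$ be a place of $F(\zeta_N)$ at which the cover has good reduction. Its norm $q$ is 1 modulo $N$. Put $U=E_t\setminus\{\pm S\}$. Each $Z\in U(\mathbb F_q)$ has a Frobenius element $\phi_Z\in\langle u\rangle$ in the cover.

For $\theta\neq1$, the Lefschetz formula gives
$$\operatorname{tr}(\mathrm{Frob}_v\mid V_\theta)=-\sum_{Z\in U(\mathbb F_q)}\theta(\phi_Z).$$
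Conventions that invert $\theta$ do not matter, because $V_\theta\cong V_{\theta^{-1}}$. For $\theta=1$ the trace is $q-1-\#U(\mathbb F_q)$, so the same formula holds modulo $N$.

The characters $\theta$ and $\theta'$ agree in characteristic $l$. By Chebotarev, the two residual representations have equal traces. In dimension 2 and odd characteristic, the trace determines the semisimplification. ∎

**Theorem 3.4.** *Every elliptic curve over a totally real field is modular.*

*Proof.* CM curves are modular by automorphic induction. So let $E/F$ be as above. Choose characters $\eta$ and $\psi$ of orders 3 and $p$.

By Hilbert irreducibility, choose $t\in F$ such that the Galois image on $J[5N]$ over $F(\zeta_{5N})$ contains the geometric monodromy. If $\theta$ has prime order different from $l$, then $\theta(c)$ is nonzero in characteristic $l$. The two matrices of Lemma 3.1 then have no common eigenline. Hence $\overline V_\theta$ is irreducible on $G_{F(\zeta_{5N})}$ for
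$$(\theta,l)=(\eta,5),\quad(\eta,p),\quad(\psi,3).$$
By the choice of $p$, the representation $\overline V_1$ is irreducible on $G_{F(\zeta_N)}$ for $l=p$.

Theorem 2.2 shows that $W_\eta$ is modular. Lemma 3.3 gives the chain of congruences
$$W_\eta\ \overset{p}{\equiv}\ W_{\eta\psi}\ \overset{3}{\equiv}\ W_\psi\ \overset{p}{\equiv}\ W_1$$
on $G_{F(\zeta_N)}$. At each step the common reduction is irreducible there. By Schur's lemma, the two reductions on $G_{F^+}$ differ at most by the quadratic character of $F(\zeta_N)/F^+$. So Theorem 2.1 carries modularity along the chain.

Thus $E_t$, and hence $E$, is modular over $F^+$. Lemma 2.4 gives modularity over $F$. ∎

## 4 The field of an isogeny class

Let $E/\overline{\mathbb Q}$ have no CM, and put $k=k(E)$. We follow [Ri].

For $\sigma\in G_k$ choose an isogeny $\mu_\sigma:E^\sigma\to E$, locally constant in $\sigma$, with $\mu_1=1$. The automorphisms $R(\sigma)=\mu_\sigma\circ\sigma$ of $V_lE$ satisfy
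$$R(\sigma)R(\tau)=\kappa(\sigma,\tau)R(\sigma\tau)$$
for a locally constant cocycle $\kappa$ with values in $\mathbb Q^\times$. Their classes modulo scalars define $r_l$, which is independent of the choices.

By Tate's theorem, $H^2(G_k,\overline{\mathbb Q}^\times)=0$ for the trivial action. So $\kappa$ is the coboundary of a locally constant function $b$. Then
$$\rho_l=b^{-1}R:G_k\to\mathrm{GL}_2(\overline{\mathbb Q}_l)$$
is a representation lifting $r_l$. It agrees with $\rho_{E,l}$ on an open subgroup. By Serre's theorem it is irreducible on every open subgroup.

Let $\pi$ be cuspidal of parallel weight 2 over a totally real field $F$. We say that $\pi$ *belongs to* $E$ if $\rho_{\pi,l}$ and $\rho_{E,l}$ are isomorphic on some open subgroup of $G_F$. Both lie in compatible systems, so this does not depend on $l$.

**Lemma 4.1.** *Suppose that $\pi$ belongs to $E$. Then $k\subset F$, and the projectivization of $\rho_{\pi,l}$ is $r_l|_{G_F}$. For a finite place $w\nmid l$, the representation $\pi_w$ is essentially square-integrable if and only if $r_l(G_{F_w})$ is not contained in a torus.*

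*Proof.* For $\sigma\in G_F$, the representation $\rho_{\pi,l}$ is isomorphic to its conjugate by $\sigma$. So $E$ and $E^\sigma$ have isomorphic rational Tate modules over some number field. They are isogenous by Faltings' theorem, and hence $k\subset F$.

After conjugation, the two projective representations agree on an open normal subgroup of $G_F$. Its image is Zariski dense in $\mathrm{PGL}_2$ and so has trivial centralizer. Therefore they agree on $G_F$.

For the last assertion we use local-global compatibility [Ca], [Ta]. If $r_l(G_{F_w})$ lies in a torus, then $\rho_{\pi,l}|_{G_{F_w}}$ is a sum of two characters, so $\pi_w$ is a principal series.

Conversely, suppose $\pi_w$ is a principal series. Then inertia has finite image, so $E$ has potentially good reduction at the corresponding place. A power of Frobenius therefore acts semisimply. So the local representation is semisimple, hence a sum of two characters. ∎

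**Lemma 4.2.** *If $k$ is totally real and $l$ is large, then $\rho_l$ becomes modular over a finite totally real Galois extension of $k$.*

*Proof.* Choose a number field $M\supset k$ over which $E$ is defined and $\rho_l=\rho_{E,l}$. For large $l$, the prime $l$ is unramified in $M$, the curve has good reduction above $l$, and its mod $l$ image contains $\mathrm{SL}_2(\mathbb F_l)$. This verifies every hypothesis of Theorem 2.3 except oddness.

Let $\iota$ be the complex conjugation of $\mathbb C$. Then $R(\iota)$ comes from an orientation-reversing automorphism of $H_1(E(\mathbb C),\mathbb Q)$, so it is not scalar. Thus $\rho_l(\iota)$ is a non-scalar involution and has determinant $-1$. The same argument for the conjugates of $E$ treats the other real places. ∎

## 5 Shimura curves

Let $B/F$ be a quaternion algebra as in the introduction. Let $\Pi(B)$ be the set of cuspidal $\pi$ of parallel weight 2 that are essentially square-integrable at every finite place where $B$ ramifies.

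**Proposition 5.1.** *A non-CM complex elliptic curve $E$ is covered by a Shimura curve arising from $B$ if and only if $j(E)$ is algebraic and some $\pi\in\Pi(B)$ belongs to $E$.*

*Proof.* Let $X_U/F$ be the canonical models of the adelic Shimura curves for $B^\times$. As the levels vary, their geometric components are cofinal with the curves $\Gamma\backslash D$ for $\mathrm{SL}_1(B)$. So $E$ is covered if and only if it is a quotient of some $\mathrm{Jac}(X_U)_{\mathbb C}$. Such a quotient has algebraic $j$-invariant.

By the Jacquet–Langlands correspondence and [Ca], the representation $V_l\mathrm{Jac}(X_U)\otimes\overline{\mathbb Q}_l$ is a sum of representations $\rho_{\pi,l}$ with $\pi\in\Pi(B)$. Each of them occurs for small enough $U$. Now apply Faltings' isogeny theorem. ∎

**Proposition 5.2.** *A non-CM complex elliptic curve is covered by a Shimura curve if and only if it satisfies conditions (1) and (2) of Theorem A.*

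*Proof.* Suppose $E$ is covered by a curve arising from $B/F$. By Proposition 5.1 and Lemma 4.1, $j(E)$ is algebraic and $k\subset F$. This gives (1).

If $[k:\mathbb Q]$ is even, so is $[F:\mathbb Q]$. Then $B$ ramifies at an odd number of real places, and hence at some finite place $w$. By Lemma 4.1, the place of $k$ below $w$ is discrete. This gives (2).

Conversely, assume (1) and (2), and take $L/k$ as in Lemma 4.2. We descend to the fixed field of a solvable subgroup $H\subset\mathrm{Gal}(L/k)$, a device also used in [Sn].

- If $[k:\mathbb Q]$ is odd, let $H$ be a Sylow 2-subgroup. Then $F=L^H$ has odd degree.
- Otherwise, let $H$ be a decomposition group at a discrete place $v$. Then $F=L^H$ has even degree and has a place $w$ with $F_w=k_v$.

By Lemma 2.4, $\rho_l|_{G_F}\cong\rho_{\pi,l}$ for some $\pi$, which belongs to $E$. In the second case $\pi_w$ is essentially square-integrable, by Lemma 4.1.

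Let $B$ ramify at all real places other than $F\subset\mathbb R$, and in the second case also at $w$. This is an even set of places, and $\pi\in\Pi(B)$. Proposition 5.1 applies. ∎

This argument gives no control on $F$. Theorem 3.4 supplies it.

**Theorem 5.3.** *Let $E$ be a non-CM curve with totally real $j$-invariant. Then $\rho_l$ is modular over $k=k(E)$. If condition (2) holds, then $E$ is covered by a Shimura curve attached to $k$.*

*Proof.* We use the tree argument of Elkies [El]. Isomorphism classes of curves isogenous to $E$ correspond to families $(x_q)$, where $x_q$ is a vertex of the tree of $\mathrm{PGL}(V_qE)$ and $x_q=[T_qE]$ for almost all primes $q$. The group $G_k$ acts on these families through the $r_q$.

The orbit of $[T_qE]$ is finite, and is a single vertex for almost all $q$. Its centre is a $G_k$-stable vertex or edge. Let $x_q$ be that vertex, or the endpoint of that edge nearer to $[T_qE]$.

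The stabilizer of each $x_q$ has index at most 2 in $G_k$ and contains $G_{\mathbb Q(j(E))}$. So the resulting curve $E_0$ has a model over a field $F_0$ with
$$k\subset F_0\subset\mathbb Q(j(E)),$$
where $F_0/k$ is abelian. In particular $F_0$ is totally real.

By Theorem 3.4, $E_0/F_0$ is modular. The representations $\rho_l|_{G_{F_0}}$ and $\rho_{E_0,l}$ have the same projectivization and agree on an open subgroup. They therefore differ by a finite order character. By Lemma 2.4, $\rho_l$ is modular over $k$.

The last assertion follows from the proof of Proposition 5.2 with $L=k$. ∎

## 6 Shimura varieties of higher dimension

**Proposition 6.1.** *A non-CM elliptic curve covered by a Shimura variety is covered by a Shimura curve.*

*Proof.* Let $f:X=\Gamma\backslash D\to E$ be non-constant. Shrink $\Gamma$ to a product of neat subgroups of the $\mathbb Q$-simple factors of $G$. Restricting $f$ to a suitable slice, we may assume that $G$ is $\mathbb Q$-simple.

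The map $f$ extends to a smooth compactification $\overline X$, and $H^1(\overline X,\mathbb C)$ injects into $H^1(X,\mathbb C)$. So $\Gamma$ has infinite abelianization. By Margulis' normal subgroup theorem, $G(\mathbb R)$ has real rank one. Thus $D$ is a complex ball, say of dimension $n$. If $n=1$ we are done.

Suppose $n\geq2$. By the classification of groups of type $A_n$,
$$G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SU}(B,*).$$
Here $K/F$ is a CM extension, $B$ is central simple of degree $n+1$ over $K$, and $*$ is an involution of the second kind. The signature is $(n,1)$ at one real place and definite at the others.

*Case 1: $B$ is a matrix algebra.* Then $G$ comes from a Hermitian space $V$ over $K$. The lift of $f$ to $D$ is non-constant on some complex geodesic. Such geodesics correspond to planes of signature $(1,1)$ in $V\otimes_K\mathbb C$.

Non-constancy is an open condition on the plane, and the $K$-rational planes are dense. So $f$ is non-constant on the geodesic of a $K$-rational plane $W$. The group $\mathrm{SU}(W)$ is the norm one group of a quaternion algebra over $F$ split at exactly one real place. It meets $\Gamma$ in a congruence subgroup. The corresponding Shimura curve maps algebraically to $X$ and covers $E$.

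*Case 2: $B$ is not a matrix algebra.* We derive a contradiction.

First, $X$ is compact. If $F\neq\mathbb Q$, this holds because $G(\mathbb R)$ has a compact factor. If $F=\mathbb Q$ and $G$ were isotropic, its real rank would be at least the index of $B$, which is at least 2.

Let $G'$ be the unitary similitude group with rational similitude factor. It defines PEL Shimura varieties $\mathrm{Sh}_U$. For small $U$, some component of $\mathrm{Sh}_U(\mathbb C)$ covers $X$. Indeed, the similitude factor and the reduced norm of an element of $G'(\mathbb Q)\cap U$ are roots of unity, so they are trivial for small $U$. Hence, for some number field $M$, there is a $G_M$-equivariant embedding
$$H^1(E_{\overline{\mathbb Q}},\overline{\mathbb Q}_l)\hookrightarrow H^1(\mathrm{Sh}_{U,\overline{\mathbb Q}},\overline{\mathbb Q}_l).$$

Choose a large prime $q$ that splits completely in $MK$. Then $G'$ is split over $\mathbb Q_q$, the level at $q$ is hyperspecial, and $E$ and $\mathrm{Sh}_U$ have good reduction above $q$.

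The spherical Hecke algebra at $q$ is commutative and commutes with $G_M$. Since $H^1(E)$ is irreducible, we may choose the embedding so that its image lies in a Hecke eigenspace. By Matsushima's formula, the eigenvalues are those of a unitary unramified representation of $G'(\mathbb Q_q)$.

For PEL Shimura varieties whose group is split at $q$, Wedhorn's congruence relation [We] says that Frobenius is annihilated by the Hecke polynomial. In our signature, the roots of this polynomial on the eigenspace are
$$q^{n/2}\,\xi\,s_i\qquad(1\le i\le n+1).$$
Here $|\xi|=1$, and the $s_i$ are the Satake parameters of a unitary unramified representation of $\mathrm{GL}_{n+1}(\mathbb Q_q)$.

The two Frobenius eigenvalues of $E$ have absolute value $q^{1/2}$. They are distinct, since $4q$ is not a square. So at least two indices satisfy
$$\log_q|s_i|=-\frac{n-1}{2}.$$

By Tadić's classification [Td], the multiset of the $\log_q|s_i|$ is a disjoint union of strings
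$$x+\tfrac{m-1}2,\ x+\tfrac{m-3}2,\ \dots,\ x-\tfrac{m-1}2,\qquad |x|<\tfrac12.$$
A string containing $-(n-1)/2$ has $x=0$ and $m\geq n$, and contains that number once. Two such strings give $2n\leq n+1$, contradicting $n\geq2$. ∎

**Theorem 6.2.** *For a complex elliptic curve $E$, the following are equivalent:*

- *$E$ is covered by a Shimura variety;*
- *$E$ is covered by a Shimura curve;*
- *$E$ has CM, or satisfies conditions (1) and (2) of Theorem A.*

*Proof.* CM curves are covered by modular curves [Sh]. For the others, combine Propositions 5.2 and 6.1. ∎

Together with Theorems 3.4 and 5.3, this also proves Theorem B.

## 7 Exceptional curves

Put $P(z)=37z^2+16z+32$ and $\Delta_0=P^3-1728$. Direct expansion gives
$$P-12=(6z+2)^2+(z-4)^2,$$
$$P^2+12P+144=(37z^2+16z-36)^2+(74z+16)^2.$$
So their product $\Delta_0$ is a sum of two squares in $\mathbb Z[z]$, and it has no real zero. The curve
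$$\mathcal E_z:\quad y^2=x^3-3P\Delta_0\,x+2\Delta_0^2$$
has $j$-invariant $P^3$ and discriminant $2^{12}3^6\Delta_0^3$.

**Lemma 7.1.** *Let $F$ be totally real and $z\in1+6\mathcal O_F$. For every finite place $v\nmid l$, the representation $\rho_{\mathcal E_z,l}|_{G_{F_v}}$ is a sum of two characters over $\overline{\mathbb Q}_l$.*

*Proof.* The $j$-invariant is integral, so the curve has potentially good reduction and the local representation is semisimple. It suffices to show that its image is abelian.

If $v\mid6$, then $j\equiv1\pmod v$. The reduced curve has automorphism group $\{\pm1\}$, and inertia acts through this group [ST]. So the image is abelian.

If $v\nmid6$, inertia acts through a tame cyclic group of order $12/\gcd(12,3v(\Delta_0))$. If $v(\Delta_0)$ is even, this group lies in $\{\pm1\}$.

If $v(\Delta_0)$ is odd, the group has order 4. Since $\Delta_0$ is a sum of two squares with odd valuation, $-1$ is a square in the residue field. Thus $\mathrm Nv\equiv1\pmod4$, and Frobenius commutes with the image of inertia. ∎

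**Theorem 7.2.** *Let $F$ be totally real of degree $d$. If $d$ is odd, every elliptic curve over $F$ is covered by a Shimura curve. If $d$ is even, there is a congruence class of $z\in\mathcal O_F$ for which no $\mathcal E_z$ is covered by a Shimura variety.*

*Proof.* For a non-CM curve $E/F$ we have $k(E)\subset F$. So the case of odd $d$ follows from Theorem 6.2.

Let $d$ be even. Choose a large prime $q$ that splits completely in $F$, with primes $\mathfrak q_1,\dots,\mathfrak q_d$ above it. The polynomial $P^3$ takes at least $q/6$ values on $\mathbb F_q$.

The curves over $\mathbb F_q$ in one geometric isogeny class have at most six Frobenius traces. Indeed, in the ordinary case Frobenius generates a prime above $q$ in a fixed imaginary quadratic field, and in the supersingular case the trace is 0. Each trace accounts for $O(q^{1/2}\log^2q)$ values of $j$ [Le, Proposition 1.9].

We can therefore choose $z_1,\dots,z_d\in\mathbb F_q$ such that the invariants $P(z_i)^3$ lie in distinct geometric isogeny classes. Take any $z\in\mathcal O_F$ with
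$$z\equiv1\pmod6,\qquad z\equiv z_i\pmod{\mathfrak q_i}\quad(1\le i\le d).$$

At a fixed prime of $\overline{\mathbb Q}$ above $q$, the $d$ conjugates of $\mathcal E_z$ reduce to curves with the invariants $P(z_i)^3$. So these conjugates are pairwise non-isogenous. All conjugates of a CM curve are isogenous, so $\mathcal E_z$ has no CM. Moreover $k(\mathcal E_z)=F$.

This field has even degree, and by Lemma 7.1 it has no discrete place. By Theorem 6.2, no Shimura variety covers $\mathcal E_z$. As $z$ runs through its congruence class, $P(z)^3$ takes infinitely many values. ∎
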